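\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\re}{Re}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title[Rigidity of germs of H\'enon maps]{Rigidity of parabolic and homoclinic germs of H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a loxodromic polynomial automorphism of $\C^2$, such as a H\'enon map, is determined by its germ at a semi-parabolic fixed point: every local analytic conjugacy to another loxodromic automorphism is the restriction of a polynomial automorphism. The same holds at non-linearizable neutral fixed points, and for conjugacies defined near a single homoclinic orbit. Consequently, real-analytic conjugacies between real H\'enon maps of positive entropy are polynomial.
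\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Holomorphic germs with an eigenvalue equal to $1$ are not classified by finitely many numbers. In one variable, \'Ecalle and Voronin \cite{Ec,Vo} showed that the moduli of a parabolic germ are functions, the horn maps. In two variables, semi-parabolic germs have analogous transition maps \cite{Ue,BSU}.

A polynomial dynamical system depends on only finitely many parameters, so one may hope to recover it from its germ at such a fixed point (see \cite{CEP}). Lomonaco and Mukherjee \cite{LM} and Inou and Mukherjee \cite{IM} did this for unicritical polynomials in one variable. They locate the critical value by means of the horn maps, use it to enlarge the domain of the local conjugacy, and conclude with the help of Inou's extension theorem for conjugacies between polynomial-like maps \cite{In}. In this paper we prove the local-to-global principle in dimension two, for polynomial automorphisms of any degree and any Jacobian.

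A polynomial automorphism $f$ of $\C^2$ is \emph{loxodromic} if the degrees of its iterates $f^{\circ n}$ grow exponentially. These are exactly the automorphisms of positive entropy, and the basic examples are the maps $(x,y)\mapsto(x^2+c-by,x)$. The \emph{multipliers} of a fixed point $p$ are the eigenvalues of $Df(p)$. The point is \emph{semi-parabolic} if one multiplier is a root of unity and the other is off the unit circle. Our first theorem is the following. It applies to periodic points after passing to iterates.

\begin{theorem}[Parabolic Germs Determine H\'enon Maps]\label{thmA}
Let $f$ and $g$ be loxodromic automorphisms of $\C^2$, and let $p$ be a fixed point of $f$. Suppose that
\begin{enumerate}
\item[(i)] some multiplier of $p$ is a root of unity, or
\item[(ii)] both multipliers have modulus one and $f$ is not linearizable at $p$.
\end{enumerate}
Then every germ of biholomorphism $\phi$ at $p$ with $\phi\circ f=g\circ\phi$ is the germ of a polynomial automorphism of $\C^2$.
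\end{theorem}

Our second theorem is the two-dimensional counterpart of Inou's theorem. A point $z\neq p$ is \emph{homoclinic} to a saddle $p$ if $f^{\circ n}(z)\to p$ as $n\to\pm\infty$. No transversality is required.

\begin{theorem}[Homoclinic Orbits Determine H\'enon Maps]\label{thmB}
Let $f$ and $g$ be loxodromic automorphisms of $\C^2$, let $z$ be homoclinic to a saddle fixed point $p$ of $f$, and put $\Lambda=\{p\}\cup\{f^{\circ n}(z):n\in\Z\}$. Let $\phi$ be a holomorphic map defined near $\Lambda$, with $D\phi(p)$ invertible and $\phi\circ f=g\circ\phi$ near $\Lambda$. Then $\phi$ agrees near $\Lambda$ with a polynomial automorphism that conjugates $f$ to $g$.
\end{theorem}

In particular, the germ of $f$ along any horseshoe determines an iterate of $f$ up to polynomial conjugacy. This has a consequence in the real plane.

\begin{corollary}[Real H\'enon Maps]\label{cor}
Let $f$ and $g$ be loxodromic automorphisms with real coefficients, and suppose that $f$ has positive topological entropy on a compact invariant subset of $\R^2$. Then every real-analytic diffeomorphism of $\R^2$ that conjugates $f$ to $g$ is a polynomial automorphism.
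\end{corollary}

The closest earlier result is due to Cantat and Dujardin \cite{CD1}. Confirming a conjecture of Friedland and Milnor \cite{FM}, they proved that a biholomorphism of \emph{all of} $\C^2$ that conjugates two loxodromic automorphisms is polynomial. We use their theorem in the last step of our proof. They also observed that the real statement fails in general, and suggested that some rigidity might hold in positive entropy \cite[\S 3(b)]{CD1}. Their proof starts from the fact that a global conjugacy matches the sets of points with bounded forward orbit. A local conjugacy has no evident reason to do so, since one cannot see from a neighborhood of $p$ or $\Lambda$ which orbits escape to infinity. This is the main difficulty here.

The conclusion of Theorem \ref{thmA} fails whenever $f$ is linearizable at $p$. Indeed, the germ then has an uncountable centralizer, whereas the polynomial centralizer of $f$ is countable \cite{La}. One class of non-hyperbolic fixed points remains, and we do not treat it: non-linearizable points with one irrationally neutral multiplier and one multiplier off the unit circle, such as semi-Cremer points.

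Like Inou, we study the dynamics induced on the analytic continuation of $\phi$. Critical points and the uniformization theorem are not available in our setting, and their place is taken by a Liouville theorem for square-integrable holomorphic $2$-forms.

The plan is as follows. Section \ref{prelim} collects the facts that we quote. In Section \ref{foliation} we study the foliation of the escaping set, and show that it extends across no point of the Julia set (Theorem \ref{natural}). Section \ref{proofs} contains the proofs of the main results. Lemma \ref{liouville} is the Liouville theorem. Lemma \ref{matching} deduces from it that the continuation of $\phi$ respects the foliations of both escaping sets. In Lemma \ref{global} we continue $\phi$ along the leaves to the whole plane.

\section{Preliminaries}\label{prelim}

By a \emph{H\'enon map} we mean a finite composition of maps $(x,y)\mapsto(P(x)-ay,x)$ with $a\neq0$ and $P$ monic of degree at least two. Every loxodromic automorphism is polynomially conjugate to a H\'enon map \cite{FM}, so we work with H\'enon maps from now on. The inverse of a H\'enon map is linearly conjugate to a H\'enon map. Hence each statement about forward iterates has a counterpart for backward iterates.

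Let $f$ be a H\'enon map of degree $d$ and Jacobian $b$, and put $\Omega=\dd x\wedge\dd y$. Let $K^\pm$ be the set of points with bounded forward, respectively backward, orbit. Put $U^\pm=\C^2\setminus K^\pm$, $J^\pm=\partial K^\pm$ and $K=K^+\cap K^-$. The following facts are in \cite{FM,BS,BLS,HO}.

\begin{enumerate}
\item[(H1)] The Green functions $G^\pm=\lim d^{-n}\log^+\|f^{\circ\pm n}\|$ are continuous and plurisubharmonic (psh), and $G^\pm\circ f=d^{\pm1}G^\pm$. The function $G^\pm$ vanishes on $K^\pm$, and is positive and pluriharmonic on the connected set $U^\pm$. The function $\max(G^+,G^-)$ is proper. The iterates $f^{\circ n}$, $n\geq0$, are locally bounded on $\Int K^+$.
\item[(H2)] For large $R$, the set $V=\{|x|>R,\ |y|<|x|\}\subset U^+$ is forward invariant and absorbs every orbit in $U^+$. On $V$ we have $G^+=\log|\beta|$, where the B\"ottcher function $\beta$ is holomorphic and $\beta/x\to1$ uniformly as $x\to\infty$. On $K^-\cup f(V)$ we have $|y|\leq C(1+|x|)^{1/2}$.
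\item[(H3)] If $|b|\leq1$, then $K^-\setminus K$ has measure zero, so $\Int K^-$ is bounded. If $|b|=1$, then $\Int K^+=\Int K^-$.
\item[(H4)] Each iterate of $f$ has a finite non-empty set of fixed points. There are infinitely many saddle periodic points, and no invariant algebraic curve.
\end{enumerate}
The closure of $K^+$ in $\PP^2$ is $K^+\cup\{I\}$, where $I=[0:1:0]$. Dinh and Sibony \cite{DS} proved the following.
\begin{enumerate}
\item[(H5)] Every positive $\dd\dd^c$-closed $(1,1)$-current on $\PP^2$ supported in $K^+\cup\{I\}$ is a multiple of the Green current, whose support is $J^+\cup\{I\}$.
\end{enumerate}

Near an isolated fixed point with multipliers $1$ and $\mu$, where $0<|\mu|<1$, there are holomorphic coordinates in which the map reads
\begin{equation}\label{normal}
(x,y)\mapsto\Big(x-\tfrac1k x^{k+1}+ax^{2k+1}+O(x^{2k+2}),\ \mu y+O(x)\Big).
\end{equation}
Here $k\geq1$, $a\in\C$, and the error terms are uniform in $y$. This is due to Ueda and Hakim \cite{Ue,Ha}; see also \cite[\S 3]{RT}.

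A \emph{Riemann domain} is a connected complex surface with a local biholomorphism to $\C^2$. We use the theorems of Cartan--Thullen, Levi, Oka and Docquier--Grauert in the following forms (see \cite{JP}). A Riemann domain that is Stein over a neighborhood of each point of $\C^2$ is Stein, and so is a locally pseudoconvex domain in a Stein manifold. If $u\geq0$ is continuous and psh on a Stein manifold, then the components of $\{u<c\}$ and of $\Int\{u=0\}$ are Stein. The \emph{domain of existence} of a germ of holomorphic map, or of meromorphic function, is its connected component in the corresponding sheaf of germs. It is a Stein Riemann domain.

Let $S$ be a Riemann surface, with a local coordinate $\tau$ centered at a marked point. The Green function with this pole has the form $-\log|\tau|+\lambda+o(1)$, and $\lambda$ is called the \emph{Robin constant}. We put $\lambda=+\infty$ if there is no Green function. In that case every subharmonic function on $S$ that is bounded above is constant.

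\begin{theorem}[Yamaguchi \cite{Ya1,Ya2}]\label{yamaguchi}
Let $\mathcal D$ be a Stein Riemann domain over the $(s,\tau)$-plane, with a section over the line $\tau=0$. For $s\in\C$, let $\lambda(s)$ be the Robin constant, at the section, of the component of the fiber over $s$ that meets the section. Then $\lambda$ is superharmonic or identically $+\infty$.
\end{theorem}

The theorem is often stated for connected fibers, and the general case reduces to that one. Indeed, the union of the components that meet the section is open, and in each small bidisk of $\mathcal D$ it is a product of two planar open sets. So it is Stein.

\section{The B\"ottcher foliation}\label{foliation}

The closed holomorphic $1$-form $\eta^\pm=2\partial G^\pm$ defines the \emph{B\"ottcher foliation} of $U^\pm$. We define a holomorphic vector field $\xi^\pm$ on $U^\pm$, tangent to this foliation, by $\Omega(\cdot,\xi^\pm)=\eta^\pm$. Then
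\begin{equation}\label{equiv}
f^*\xi^+=\frac db\,\xi^+,\qquad \xi^+=\frac1\beta\Big(\beta_x\frac{\partial}{\partial y}-\beta_y\frac{\partial}{\partial x}\Big)\ \text{ on }V.
\end{equation}
By (H2) and Cauchy's estimates, $x\xi^+\to\partial/\partial y$ uniformly as $x\to\infty$ with $|y|\leq|x|/2$. It follows that $\xi^+$ and $\eta^+$ have no zeros in $U^+$. Hubbard and Oberste-Vorth \cite{HO} showed that the leaves are copies of $\C$. We need a slightly more precise statement.

\begin{lemma}[Completeness of the Leaves]\label{flow}
The vector field $\xi^+$ is complete on $U^+$. Let $\Phi^+_w$, $w\in\C$, be its flow. For $z\in U^+$, the set $T=\{w:\Phi^+_w(z)\in U^-\}$ is connected and contains arbitrarily large circles centered at $0$. The vectors $\xi^+$ and $\xi^-$ are linearly independent at $\Phi_w^+(z)$ for a dense set of $w\in T$.
\end{lemma}

\begin{proof}
Write $f^{\circ n}(z)=(x_n,y_n)$ and use the coordinates $(x',y')=(x/x_n,y/x_n)$. On $\{|x'-1|<1/4,\ |y'|<1/3\}$, the field $x_n^2\xi^+$ converges uniformly to $(1/x')\,\partial/\partial y'$. The point $f^{\circ n}(z)$ converges to $(1,0)$. So for large $n$ its trajectory under $x_n^2\xi^+$ is defined for times $|\tau|\leq1/4$ and is close to $\tau\mapsto(1,\tau)$. For $|\tau|=1/4$ the trajectory lies in $U^-$, by (H2).

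By \eqref{equiv}, $\Phi^+_w(z)$ is therefore defined for $|w|\leq\rho_n:=|d/b|^n|x_n|^2/4$, and lies in $U^-$ when $|w|=\rho_n$. Since $|x_n|$ grows doubly exponentially, $\rho_n\to\infty$.

The function $u(w)=G^-(\Phi^+_w(z))$ is subharmonic, and $T=\{u>0\}$. By the maximum principle each component of $T$ is unbounded, so it meets the circle $|w|=\rho_n$ for all large $n$. Hence $T$ is connected. If the harmonic function $u|_T$ were constant, then $T=\C$. As $G^+$ is constant along the orbit, the orbit would be bounded, contrary to Liouville's theorem. So the critical points of $u|_T$ are isolated. They are exactly the points where $\xi^+$ and $\xi^-$ are dependent.
\end{proof}

The next lemma is an extension theorem of Hartogs type for the escaping set.

\begin{lemma}[Extension from the Escaping Set]\label{extension}
Let $\pi:Y\to\C^2$ be a Stein Riemann domain with an automorphism $F$ such that $\pi\circ F=f\circ\pi$. Suppose that every point of $U^+$ has exactly one preimage in $Y$, and that $\pi(Y)\neq U^+$. Then $\pi$ is a biholomorphism onto $\C^2$.
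\end{lemma}

\begin{proof}
Call a curve $\gamma(t)=(P(t),Q(t))$ \emph{admissible of degree} $D\geq1$ if $P$ is a monic polynomial of degree $D$ and $Q$ is a polynomial of smaller degree. For large $t$ we then have $\gamma(t)\in V$ and $G^+(\gamma(t))=D\log|t|+o(1)$. Consider the component of
$$\{(t,a)\in\C\times Y:\gamma(t)=\pi(a)\}$$
that contains the points with large $t$. Add to it one point over $t=\infty$, and call the resulting Riemann surface $Y_\gamma$. Let $\lambda(\gamma)$ be its Robin constant at $\infty$ in the coordinate $\tau=1/t$.

\smallskip
\noindent\textbf{Step 1: $\lambda(\gamma)\geq0$, with strict inequality for some $\gamma$ of degree two.}
The set $W=\gamma^{-1}(U^+)\cup\{\infty\}$ is connected by the maximum principle, and it embeds in $Y_\gamma$. Suppose that $Y_\gamma$ has a Green function $\mathfrak g$ with pole at $\infty$. Then $\mathfrak g-D^{-1}G^+\circ\gamma$ is harmonic on $W$, and its value at $\infty$ is $\lambda(\gamma)$. It is non-negative by the minimum principle. If $W$ has a boundary point in $Y_\gamma$, then this function has a positive limit there, and so $\lambda(\gamma)>0$.

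By hypothesis, $\pi^{-1}(U^+)$ has a boundary point $a_0$ in $Y$. Let $B$ be a ball centered at $z_0=\pi(a_0)\in J^+$ that lifts to a neighborhood of $a_0$, and choose $z_1\in B\cap U^+$. For small $\epsilon>0$ the curve
$$\gamma(t)=z_0+(t/\epsilon)(z_1-z_0)+(t(t-\epsilon),0)$$
joins $z_0$ to $z_1$ inside $B$ as $t$ runs over $[0,\epsilon]$. This path lifts to $Y_\gamma$, so $\lambda(\gamma)>0$.

\smallskip
\noindent\textbf{Step 2: $\lambda(\gamma)=+\infty$ for every admissible $\gamma$.}
Let $\gamma_0$ and $\gamma_1$ be admissible of degree $D$. Then so is $\gamma_s=(1-s)\gamma_0+s\gamma_1$ for all $s\in\C$. The manifold $\{(s,t,a):t\neq0,\ \gamma_s(t)=\pi(a)\}$ is Stein, and it is unramified over the $(s,\tau)$-plane. It has exactly one sheet near the line $\tau=0$. After adding that line, it is Stein over a neighborhood of each point of the plane, so the component containing the line is a Stein Riemann domain.

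Deleting the discrete set $\{t=0\}$ from $Y_{\gamma_s}$ does not change its Robin constant. By Theorem \ref{yamaguchi} and Step 1, $s\mapsto\lambda(\gamma_s)$ is identically $+\infty$ or is a non-negative superharmonic function on $\C$. In both cases it is constant. Thus $\lambda(\gamma)=\lambda_D$ depends only on the degree.

The curve $\gamma(t^k)$ is admissible of degree $kD$. Its surface is a $k$-fold branched cover of $Y_\gamma$, totally ramified over $\infty$, so $\lambda_{kD}=\lambda_D/k$. The curve $f\circ\gamma$ is admissible of degree $dD$. The map $(t,a)\mapsto(t,F(a))$ identifies $Y_\gamma$ with $Y_{f\circ\gamma}$, so $\lambda_{dD}=\lambda_D$. Hence $\lambda_1=\lambda_1/d$, while $\lambda_1=2\lambda_2>0$. It follows that $\lambda_1=+\infty$, and so $\lambda_D=+\infty$ for all $D$.

\smallskip
\noindent\textbf{Step 3: $\pi$ is injective.}
Let $\gamma(t)=(t,y_0)$ be a horizontal line and put $S=Y_\gamma$. By Step 2, $S$ carries no non-constant bounded holomorphic function, so $t:S\to\PP^1$ has dense image.

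We claim that $t$ is injective. Otherwise, some closed disk $|t-t_0|\leq r$ has two disjoint lifts $\Delta_1$ and $\Delta_2$. Put $v=\log(|t-t_0|/r)$ on $\Delta_1$, and $v=\log^+(|t-t_0|/r)$ elsewhere. Then $v$ has opposite logarithmic poles at $\infty$ and at the center of $\Delta_1$. It is subharmonic elsewhere, and bounded outside neighborhoods of the poles. Every Riemann surface carries a harmonic function with these two singularities that is bounded outside neighborhoods of them (a bipolar Green function). Subtracting it from $v$ gives a bounded subharmonic function on $S$ that is not harmonic along $\partial\Delta_2$. This is impossible, and the claim follows.

Let $Y'\subset Y$ be the union of the surfaces $S\setminus\{\infty\}$ over all $y_0$. It is open, and $\pi|_{Y'}$ has a continuous inverse $\sigma$. We show that $Y'$ is closed. Let $a\in\overline{Y'}$, let $B$ be a small bidisk around $a$, and let $\Delta$ be its horizontal disk through $a$. Then $\Delta$ is a limit of horizontal disks of $B$ contained in $Y'$. By density, some $a'\in\Delta$ has $\pi(a')\in\pi(Y')$. The map $\sigma\circ\pi$ is continuous near $a'$ and is the identity on the approximating disks, so it fixes $a'$. Hence $a'\in Y'$, and $\Delta\subset Y'$. Since $Y$ is connected, $Y'=Y$.

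\smallskip
\noindent\textbf{Step 4: $\pi$ is surjective.}
The closed set $E=\C^2\setminus\pi(Y)$ lies in $K^+$ and does not contain $z_0\in J^+$. Suppose that $E\neq\emptyset$, and let $\overline E$ be its closure in $\PP^2$. The positive $(1,1)$-currents of mass one supported in $\overline E$ form a compact convex set. By (H5), none of them is $\dd\dd^c$-closed. The Hahn--Banach theorem gives a smooth function $u$ on $\PP^2$ such that $\dd\dd^cu$ pairs positively with all of them. Testing on currents supported at one point, we see that $u$ is strictly psh near $\overline E$. For small $\epsilon>0$, the function
$$u+\epsilon\log\frac{1+|x|^2}{1+|x|^2+|y|^2}$$
is strictly psh near $E$ and tends to $-\infty$ at $I$. So its restriction to $E$ attains a maximum. But the complement of $E$ is pseudoconvex, and a strictly psh function has no local maximum on such a set $E$ \cite{Sl}. Hence $E=\emptyset$.
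\end{proof}

Brunella \cite{Br} proved that $f$ preserves no algebraic foliation. Cantat and Dujardin \cite{CD2} extended this to holomorphic foliations of $\C^2$, and obtained semi-local versions under further hypotheses. We need a purely local statement about the B\"ottcher foliation.

\begin{theorem}[The Julia Set is a Natural Boundary]\label{natural}
Let $B$ be a ball that meets $J^+$. If $\omega$ is a holomorphic $1$-form on $B$ with $\omega\wedge\eta^+=0$ on $B\cap U^+$, then $\omega=0$.
\end{theorem}

\begin{proof}
Suppose that $\omega\neq0$. Let $m=(\partial G^+/\partial y)/(\partial G^+/\partial x)$, a meromorphic function on $U^+$ that encodes the foliation. The ratio of the coefficients of $\omega$ extends $m$ meromorphically to $U^+\cup B$. Let $\pi:\mathcal M\to\C^2$ be the domain of existence of $m$, and let $\sigma:U^+\cup B\to\mathcal M$ be the section given by this extension. The action of $f$ on germs of foliations preserves the B\"ottcher foliation. So $f$ lifts to an automorphism $F$ of $\mathcal M$ that preserves $\sigma(U^+)$.

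The set $\sigma(U^+)$ is a component of $\pi^{-1}(U^+)$. Let $u$ be $0$ on $\sigma(U^+)$ and $G^+\circ\pi$ elsewhere. Then $u$ is continuous and psh, $u\circ F=d\cdot u$, and $u=0$ on $\sigma(U^+\cup B)$. The component $Y$ of $\Int\{u=0\}$ containing $\sigma(U^+\cup B)$ satisfies the hypotheses of Lemma \ref{extension}. Therefore $m$ is meromorphic on $\C^2$.

By (H2), the functions $\beta$ and $m$ extend meromorphically across an open part of the line at infinity. By Levi's extension theorem, $m$ is meromorphic on $\PP^2$, hence rational. This contradicts Brunella's theorem; for completeness, here is a direct argument.

The foliation is given by a polynomial $1$-form $\alpha$ with finitely many zeros, and $f^*\alpha=c\alpha$ for some $c\in\C^*$. Write $\dd\alpha=\kappa\Omega$. Then $b\,\kappa\circ f=c\kappa$, so the zero set of $\kappa$ is invariant, and $\kappa$ is constant by (H4). If $\kappa=0$, then $\alpha=\dd P$ for a polynomial $P$. The level set of $P$ through a fixed point of $f$ is then an invariant curve, contrary to (H4). If $\kappa\neq0$, then $c=b$, so the vector field dual to $\alpha$ with respect to $\Omega$ is $f$-invariant. It must vanish at each of the infinitely many saddle periodic points, which is again a contradiction.
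\end{proof}

\section{Proof of the Theorems}\label{proofs}

Let $f$ and $g$ be H\'enon maps, let $p$ be a fixed point of $f$, and let $\phi$ be a germ of biholomorphism at $p$ with $\phi\circ f=g\circ\phi$. The two maps then have the same Jacobian $b$. Let $X$ be the domain of existence of $\phi$. Its points are the germs $\psi:(\C^2,z)\to\C^2$ obtained from $\phi$ by analytic continuation, and we write $o\in X$ for the original germ. Put
$$\pi_1(\psi)=z,\qquad \pi_2(\psi)=\psi(z),\qquad F(\psi)=g\circ\psi\circ f^{-1}.$$
The map $F$ is a homeomorphism of the sheaf of germs and fixes $o$. So it is an automorphism of the Stein surface $X$, with $\pi_1\circ F=f\circ\pi_1$ and $\pi_2\circ F=g\circ\pi_2$. We also put
$$G_1^\pm=G_f^\pm\circ\pi_1,\qquad G_2^\pm=G_g^\pm\circ\pi_2,\qquad X_i^\pm=\{G_i^\pm>0\}.$$

In Lemmas \ref{liouville}, \ref{matching} and \ref{global} we assume one of the following.
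\begin{enumerate}
\item[(A)] Both multipliers of $p$ have modulus one, and $p\in J^+_f$.
\item[(B)] The multipliers of $p$ are $1$ and $\mu$, with $|\mu|\neq1$.
\item[(C)] The point $p$ is a saddle, and some point of $X$ is homoclinic to $o$ under $F$.
\end{enumerate}
These conditions are unchanged when $f$ and $g$ are replaced by their inverses; for (A) this follows from (H3). Note that $p\in J_f^+$ if and only if the forward iterates of $f$ fail to be equicontinuous at $p$. This holds in all three cases, as one sees from $Df(p)$ or from \eqref{normal}.

For a complex surface $Z$, let $A^2(Z)$ be the space of square-integrable holomorphic $2$-forms on $Z$.

\begin{lemma}[Liouville Property]\label{liouville}
Let $Z\subset X$ be a connected open set containing $o$, with $F(Z)\subset Z$ or $F^{-1}(Z)\subset Z$. Then $\dim A^2(Z)\leq1$.
\end{lemma}

\begin{proof}
By symmetry we may assume that $F(Z)\subset Z$. Let $h\,\pi_1^*\Omega\in A^2(Z)$. Since $F$ is injective, pulling back by $F$ does not increase the $L^2$ norm. Therefore
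\begin{equation}\label{growth}
\text{the functions } b^n\,h\circ F^{\circ n},\ n\geq0,\ \text{ are locally uniformly bounded on } Z.
\end{equation}
We show that $h$ is constant. There are three cases.

\smallskip
\noindent\textbf{Case 1: (both multipliers have modulus at least one).}
Since $p\in J_f^+$, the open set $W=Z\cap\{c<G_1^+<dc\}$ is non-empty for some $c>0$. Its forward images are disjoint subsets of $Z$, so $b^nh\circ F^{\circ n}\to0$ in $L^2(W)$. By \eqref{growth} and Vitali's theorem, this sequence tends to $0$ locally uniformly on $Z$.

Suppose that $h\neq0$, and let $h_0$ be the homogeneous part of lowest degree in its Taylor series at $o$. Then the orbit of $h_0$ under the linear operator $q\mapsto b\,q\circ DF(o)$ tends to $0$. This is impossible, because all eigenvalues of that operator have modulus at least one. So $h=0$.

\smallskip
In the other two cases we construct an injective holomorphic map $\Psi:\C\to Z$ that is not proper, and such that $h\circ\Psi$ is constant. This suffices. Indeed, if $h$ were not constant, then $\Psi(\C)$ would lie in an irreducible component of a level curve of $h$. The normalization of that component is a non-compact Riemann surface containing a copy of $\C$, so it equals that copy. Then $\Psi$ would be proper.

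\smallskip
\noindent\textbf{Case 2: ($p$ is a saddle).}
Let $\Psi:\C\to X$ parametrize the unstable manifold of $o$, so that $F(\Psi(t))=\Psi(\nu t)$ with $|\nu|>1$. It is injective, and its image lies in $Z$. By \eqref{growth}, $h\circ\Psi$ has polynomial growth, so it is a polynomial. By (C) there is $t_0\neq0$ with $\Psi(\nu^nt_0)\to o$ as $n\to+\infty$. Thus $\Psi$ is not proper, and the polynomial $h\circ\Psi$ is constant.

\smallskip
\noindent\textbf{Case 3: (the multipliers are $1$ and $\mu$, with $|\mu|<1$).}
We take for $\Psi$ a repelling Fatou curve. We recall its construction, because we must control it on a large domain. Use the coordinates \eqref{normal} on a small closed bidisk $N=\{|x|,|y|\leq r\}\subset Z$. In terms of $\zeta=x^{-k}$, the first component of $F$ is
$$\zeta\mapsto\zeta+1+A/\zeta+O(|\zeta|^{-1-1/k})$$
for some constant $A$. For large $L$, put
$$\mathcal P=\{t\in\C:\operatorname{dist}(t,[0,\infty))>L\},$$
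and fix a branch of $\chi(w)=(w+A\log w)^{-1/k}$ on the $4$-neighborhood of $\mathcal P$. If $w$ is within distance $1$ of $\mathcal P$ and $|y|\leq r$, then
$$F(\chi(w),y)=(\chi(w'),y'),\qquad w'=w+1+O(|w|^{-1-\delta}),\qquad|y'|\leq r,$$
where $\delta=1/(2k)$. For $t\in\mathcal P$, the points $t-l$ with $l\geq0$ lie in $\mathcal P$, and $\sum_{l\geq0}|t-l|^{-1-\delta}=O(L^{-\delta})$.

Define $\Psi_n(t)=F^{\circ n}(\chi(t-n),0)$ on $\mathcal P+n$. If $L$ is large, these estimates show by induction along the orbit that, for all $t\in\mathcal P$ and $n\geq0$,
\begin{equation}\label{petal}
\Psi_n(t)=(\chi(w_n(t)),y_n(t))\in N,\qquad|w_n(t)-t|\leq1,
\end{equation}
with $w_n$ holomorphic. For $m\leq n$ we have $\Psi_n(t)=F^{\circ m}(\Psi_{n-m}(t-m))$ on $\mathcal P+m$. The sets $\mathcal P+m$ increase to $\C$. By Montel's theorem, a subsequence of $(\Psi_n)$ converges to a holomorphic map $\Psi:\C\to Z$ with
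$$\Psi(\mathcal P+m)\subset F^{\circ m}(N)\quad\text{for all }m\geq0.$$
In particular $\Psi$ is not proper.

By \eqref{petal}, the first coordinate of $F^{\circ-m}(\Psi(t+m))$ on $\mathcal P$ is $\chi(w(t))$, where $w$ is holomorphic and $|w(t)-t|\leq1$. On the half-plane $\re t<-L-2$, Cauchy's estimate gives $|w'(t)-1|\leq1/2$. So $w$ is injective there, and takes values in $\{\re w<-L\}$, where $\chi$ is injective. Since $m$ is arbitrary, $\Psi$ is injective.

Finally, \eqref{growth} gives $|h\circ\Psi|\leq C|b|^{-m}$ on $\mathcal P+m$. Thus the entire function $h\circ\Psi$ is bounded on $\mathcal P$, and has at most exponential growth in the half-strip $\C\setminus\mathcal P$. By the Phragm\'en--Lindel\"of principle it is bounded, hence constant.
\end{proof}

We now convert the absence of $2$-forms into a constraint on psh functions. The first part of the next lemma is a standard use of $L^2$ estimates; compare \cite{GHH}.

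\begin{lemma}[Bounded Plurisubharmonic Functions]\label{psh}
Let $Z$ be a connected Stein surface with $\dim A^2(Z)\leq1$.
\begin{enumerate}
\item No bounded continuous psh function on $Z$ is strictly psh on a non-empty open set.
\item Let $u,v\geq0$ be bounded continuous psh functions on $Z$. On any open set where $v$ is pluriharmonic and $\partial v\neq0$, the function $u$ is constant along the leaves of $\ker\partial v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that such a function $u$ is strictly psh on a coordinate ball $\|z\|<1$. Let $\theta$ be a cut-off function supported in the ball and equal to $1$ near $z=0$. For large $M$, the weight $\varrho=Mu+6\theta\log\|z\|$ is psh and bounded above on $Z$, and strictly psh on the ball.

Let $q(z)$ be an affine function, and put $\alpha=\theta q\,\dd z_1\wedge\dd z_2$. The form $\bar\partial\alpha$ has compact support in the punctured ball. On a Stein manifold, the $\bar\partial$-equation for forms of top holomorphic degree is solvable in $L^2(e^{-\varrho})$ when $\varrho$ is psh and the datum is compactly supported where $\varrho$ is bounded and strictly psh \cite[Th\'eor\`eme 5.1]{De}. So $\bar\partial\alpha'=\bar\partial\alpha$ for some $(2,0)$-form $\alpha'\in L^2(e^{-\varrho})$. This form is square-integrable, and it is holomorphic near $z=0$ and vanishes there to order two. Hence $\alpha-\alpha'\in A^2(Z)$ has $1$-jet $q$. Thus $\dim A^2(Z)\geq3$, a contradiction.

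(2) Suppose not. Then there are local coordinates $(z,w)$ near a closed bidisk $B=\{|z|,|w|\leq r\}$ in which $v=\re z+\mathrm{const}$ and $u(0,\cdot)$ is not constant. Replacing $u$ by $u^2$ if necessary, we may assume that $u(0,\cdot)$ is not harmonic on $|w|<r$. Let $H(w)$ be the harmonic function with the same boundary values. Then $H(w_1)-u(0,w_1)=3\epsilon>0$ at some point $w_1$.

On $B$ we have $v^2=|z|^2/2+q$ with $q$ pluriharmonic. Consider
$$u_1=u+Mv^2,\qquad u_2=H(w)-2\epsilon+\frac{\epsilon}{2r^2}(|z|^2+|w|^2)+Mq.$$
On $B$ we have $u_1-u_2\geq u-H+\epsilon+M|z|^2/2$, and this is positive on $\partial B$ when $M$ is large. On the other hand, $u_2>u_1$ at $(0,w_1)$. The function equal to $\max(u_1,u_2)$ on $B$ and to $u_1$ elsewhere is bounded, continuous and psh on $Z$. It is strictly psh near $(0,w_1)$, contrary to (1).
\end{proof}

Put $X^\pm=X_1^\pm\cap X_2^\pm$. The next lemma shows that the continuation of $\phi$ detects the escaping sets.

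\begin{lemma}[Matching of the Foliations]\label{matching}
The Jacobian of $\phi$ is constant. For each sign, $X^\pm$ is open and closed in both $X_1^\pm$ and $X_2^\pm$, and $\partial G_1^\pm\wedge\partial G_2^\pm=0$ on $X^\pm$. At least one of $X^+$ and $X^-$ is non-empty.
\end{lemma}

\begin{proof}
Replacing $f$ and $g$ by their inverses if necessary, we assume that $|b|\leq1$. Define a holomorphic function $j$ on $X$ by $\pi_2^*\Omega=j\,\pi_1^*\Omega$. Since $f$ and $g$ have the same Jacobian, $j\circ F=j$. For $c>|j(o)|^2$, let $Z_c^\pm$ be the component containing $o$ of
$$\{G_1^\pm+G_2^\pm+|j|^2<c\}.$$
It is Stein, and $F^{\mp1}(Z_c^\pm)\subset Z_c^\pm$. By Lemma \ref{liouville}, we may apply Lemma \ref{psh} on $Z_c^\pm$ to the functions $G_1^\pm$, $G_2^\pm$ and $|j|^2$. For each sign, the sets $Z_c^\pm$ exhaust $X$ as $c\to\infty$.

It follows that $|j|^2$ is constant along the leaves of $\ker\partial G_1^+$ in $X_1^+$, and along those of $\ker\partial G_1^-$ in $X_1^-$. The set $X_1^+$ is non-empty because $p\in J_f^+$, and it meets $X_1^-$ by (H3). By Lemma \ref{flow}, the two foliations are transverse on some open set. So $|j|$ is locally constant there, and $j$ is constant on $X$. As $j(o)\neq0$, the map $\pi_2$ is a local biholomorphism.

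Hence $\partial G_2^\pm$ has no zeros on $X_2^\pm$, and $G_1^\pm$ is constant along the leaves of its kernel. In particular $\partial G_2^\pm\wedge\partial G_1^\pm=0$ on $X^\pm$. If a point of $X_2^\pm$ lay over $J_f^\pm$, then transporting $\partial G_2^\pm$ by $\pi_1$ would contradict Theorem \ref{natural} for $f^{\pm1}$. So $X_2^\pm$ does not meet $\partial X_1^\pm$, which means that $X^\pm$ is closed in $X_2^\pm$. The same argument with $\pi_2$ and $g$ shows that it is closed in $X_1^\pm$.

Suppose finally that $X^-=\emptyset$. Then $\pi_2(X_1^-)\subset\Int K_g^-$, so by (H3) there is $C>0$ with $\|\pi_2\|^2\leq C$ on $X_1^-$. Put
$$u=\max\big(0,\ G_1^-+\|\pi_2\|^2-2C\big)\ \text{ on }X_1^-,\qquad u=0\ \text{ elsewhere}.$$
This function vanishes near $\partial X_1^-$, so it is continuous and psh on $X$. It satisfies $0\leq u\leq G_1^-$. It is strictly psh on $\{G_1^->2C\}$, which is non-empty because $G_1^-\circ F^{-1}=d\cdot G_1^-$ and $X_1^-\neq\emptyset$. For large $c$, this contradicts Lemma \ref{psh}(1) on $Z_c^-$.
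\end{proof}

\begin{lemma}[From Local to Global]\label{global}
The germ $\phi$ extends to a polynomial automorphism of $\C^2$, and $X$ consists of the germs of this automorphism.
\end{lemma}

\begin{proof}
Let $\xi_i^\pm$ be the vector field on $X_i^\pm$ obtained by lifting $\xi_f^\pm$ (for $i=1$) or $\xi_g^\pm$ (for $i=2$).

\smallskip
\noindent\textbf{Step 1: $\xi_1^\pm$ is complete on $X^\pm$.}
We treat the sign $+$, and write $\Phi^f$ and $\Phi^g$ for the flows of $\xi_f^+$ and $\xi_g^+$. On $X^+$ the closed forms $\partial G_1^+$ and $\partial G_2^+$ are proportional, so their ratio is constant along the leaves. Since the Jacobian is constant, $\xi_1^+=r\,\xi_2^+$, where $r$ is holomorphic, nowhere zero, and constant along the leaves.

Let $\psi\in X^+$ be a germ at $z$, and regard $r$ as a function near $z$. For $z'$ near $z$ and small $s$ we have
$$\psi(\Phi^f_s(z'))=\Phi^g_{s\,r(z')}(\psi(z')),\qquad r(\Phi_s^f(z'))=r(z').$$
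For any $w\in\C$, define a map $\Theta_w$ near $\Phi^f_w(z)$ by
$$\Theta_w\big(\Phi_w^f(z')\big)=\Phi^g_{w\,r(z')}(\psi(z')).$$
This makes sense because both flows are complete. The two identities show that $\Theta_{w+s}=\Theta_w$ near $\Phi_w^f(z)$ for small $s$. So the germ $\psi_w$ of $\Theta_w$ at $\Phi^f_w(z)$ depends continuously on $w$ in the sheaf of germs, and $\psi_0=\psi$. Hence $\psi_w\in X$ for all $w$. Moreover
\begin{equation}\label{lift}
\pi_1(\psi_w)=\Phi^f_w(z),\qquad\pi_2(\psi_w)=\Phi^g_{w\,r(z)}(\psi(z)).
\end{equation}
Thus $w\mapsto\psi_w$ is a complete trajectory of $\xi_1^+$ in $X^+$.

\smallskip
\noindent\textbf{Step 2: $X^+\cap X_1^-\subset X^-$ and $X^-\cap X_1^+\subset X^+$.}
For $\psi\in X^+$, let $T_i=\{w:\psi_w\in X_i^-\}$. By \eqref{lift} and Lemma \ref{flow}, both $T_1$ and $T_2$ are connected and contain arbitrarily large circles centered at $0$. So they intersect. By Lemma \ref{matching}, $T_1\cap T_2$ is open and closed in each of them. Therefore $T_1=T_2$, which gives the first inclusion. The second is proved in the same way.

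\smallskip
\noindent\textbf{Step 3: $\pi_1:X^+\cup X^-\to\C^2\setminus K_f$ is a covering.}
Put $X_*=X^+\cup X^-$. By Step 2, the part of $X_*$ over $U_f^\pm$ is exactly $X^\pm$. By Step 1, the flow $\Phi^\pm$ of $\xi_f^\pm$ lifts to a complete flow $\widetilde\Phi^\pm$ on it.

Let $z\in U_f^+\cap U_f^-$ be a point at which $\xi_f^+$ and $\xi_f^-$ are independent. Then $(s,t)\mapsto\Phi_s^+\Phi_t^-(z)$ maps a small bidisk $B$ biholomorphically onto a neighborhood $W\subset U_f^+\cap U_f^-$ of $z$. The map
$$B\times\big(X_*\cap\pi_1^{-1}(z)\big)\to X_*\cap\pi_1^{-1}(W),\qquad(s,t,\psi)\mapsto\widetilde\Phi_s^+\widetilde\Phi_t^-(\psi)$$
is a homeomorphism; its inverse is obtained by running the two flows backwards. So $W$ is evenly covered.

By Lemma \ref{flow}, every point of $U_f^\pm$ is carried to such a point $z$ by some $\Phi^\pm_w$. Since $\Phi^\pm_w$ lifts to an automorphism of $X^\pm$, every point of $U_f^+\cup U_f^-=\C^2\setminus K_f$ has an evenly covered neighborhood. This set is connected and $X_*\neq\emptyset$, so the covering is surjective.

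\smallskip
\noindent\textbf{Step 4: conclusion.}
The complement of a large closed ball in $\C^2$ is simply connected and avoids $K_f$. By Step 3, $\pi_1$ has a section over it. This section is a holomorphic map from the complement of the ball to $\C^2$ whose germs belong to $X$. By Hartogs' theorem it extends to an entire map $\widehat\phi$. The germs of $\widehat\phi$ form a connected component of the sheaf, and this component meets $X$. So it equals $X$, and $\widehat\phi$ extends $\phi$.

All germs in $X$ are invertible, and inversion identifies $X$ with the domain of existence of $\phi^{-1}$. Hence $\phi^{-1}$ also satisfies (A), (B) or (C), and extends to an entire map. By the identity theorem, $\widehat\phi$ is a biholomorphism of $\C^2$ that conjugates $f$ to $g$. Such a biholomorphism is a polynomial automorphism, by \cite[Theorem A]{CD1}.
\end{proof}

It remains to check that the hypotheses of the main results lead to (A), (B) or (C).

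\begin{proof}[Proof of Theorem \ref{thmA}]
In case (i), we replace $f$ and $g$ by iterates so that one multiplier equals $1$. If the other multiplier is off the unit circle, then (B) holds.

In all remaining cases both multipliers have modulus one. Suppose that $p\in\Int K_f^+$, and place $p$ at the origin. The iterates of $f$ are bounded near $p$, so $Df(p)$ is diagonalizable. Any limit of the averages $\frac1n\sum_{l<n}Df(p)^{-l}\circ f^{\circ l}$ then linearizes $f$. In case (ii) this is excluded. In case (i) it gives a curve of fixed points, contrary to (H4). So $p\in J_f^+$, and (A) holds.

The theorem now follows from Lemma \ref{global}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\phi_a$ be the germ of $\phi$ at a point $a\in\Lambda$, and let $X$ be the domain of existence of $o=\phi_p$. The conjugacy equation says that $F^{\circ n}(\phi_z)=\phi_{f^{\circ n}(z)}$ in the sheaf of germs. These germs converge to $o$ as $n\to\pm\infty$. So they all lie in $X$, and (C) holds. By Lemma \ref{global}, the germs $\phi_a$, $a\in\Lambda$, are germs of a single polynomial automorphism. It conjugates $f$ to $g$ by the identity theorem.
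\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Katok's theorem \cite{Ka}, some iterate $f^{\circ n}$ has a saddle fixed point $p\in\R^2$ with a homoclinic point in $\R^2$. The real-analytic conjugacy $\phi$ extends holomorphically to a neighborhood in $\C^2$ of the corresponding compact set $\Lambda$. Near $\Lambda$, the extension conjugates $f^{\circ n}$ to $g^{\circ n}$. By Theorem \ref{thmB}, $\phi$ agrees near $p$ with a polynomial automorphism. Being real-analytic, it agrees with it on all of $\R^2$.
\end{proof}

\end{document}
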